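\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Sym}{\operatorname{Sym}}
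\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\DR}{\operatorname{DR}}
\newcommand{\prim}{{\operatorname{prim}}}

\newtheorem{Th}{Theorem}
\newtheorem{Coro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Hodge structures of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the primitive Hodge structure of a very general hypersurface of general type and dimension $n\ge 2$ occurs in no $n$-fold of smaller Kodaira dimension. It does not even belong to the tensor category generated by these $n$-folds and by all varieties of dimension $<n$. For instance, the motive of a very general quintic surface cannot be built from curves and elliptic surfaces. We also bound from below the genus of the curves needed to parametrise zero-cycles through correspondences.
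\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A complex variety which dominates a variety of general type of the same dimension is itself of general type. Correspondences are much more flexible than rational maps: a Godeaux surface has the rational Hodge structure of a rational surface, and many surfaces of general type have the transcendental cohomology of a K3 or of an elliptic surface. This is how results on algebraic cycles are usually carried from simple varieties to complicated ones, and one would like to know how far the process can go.

Grothendieck asked whether every variety is dominated by a product of curves, and Serre gave a counterexample \cite{GS}. Deligne proved that correspondences do not help: the Hodge structure of a very general surface of degree $\ge 5$ in $\P^3$ is not in the tensor category generated by curves \cite[\S 7]{deligne}. Schoen developed this into an obstruction against products of varieties of smaller dimension \cite{schoen}. These obstructions are read off the Lie algebra of the Mumford--Tate group, and they do not see the Kodaira dimension. A very general Weierstrass elliptic surface with $p_g\ge 2$ has a large orthogonal group as Mumford--Tate group, just as a quintic does. They therefore leave the following questions open.

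\begin{enumerate}
\item[(1)] Can the motive of every $n$-fold be built from varieties of dimension $<n$ and $n$-folds which are not of general type?
\item[(2)] Can zero-cycles of degree $0$ always be parametrised, through correspondences, by elliptic curves, or by curves of a genus depending only on $n$?
\end{enumerate}

We know of no earlier answer to either question, even for $n=2$. We show that both answers are negative for every $n\ge 2$, and we determine exactly the degrees in which (1) fails for a very general hypersurface.

In the statements below, $X\subset \P^{n+1}_\C$ is a very general hypersurface of dimension $n\ge 2$ and degree $d\ge n+3$. The exceptional set of hypersurfaces does not depend on the other data.

\begin{Th}\label{T1}
Let $Y$ be a smooth projective $n$-fold. If there is a nonzero morphism of Hodge structures
\[H^n(X,\Q)_\prim\to H^n(Y,\Q),\]
then $Y$ is of general type.
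\end{Th}

See cor. \ref{c.gt}. The bound on $d$ is optimal, since $X$ is not of general type for $d\le n+2$. The example $Y=X\times \P^1$ shows that the dimension of $Y$ has to be restricted. The theorem applies in particular to an $n$-dimensional subvariety of any symmetric power of $X$ on which the trace of some holomorphic $n$-form is nonzero.

\begin{Coro}\label{C1}
The Hodge structure $H^n(X,\Q)_\prim$ is not in the Tannakian category generated by the cohomology of the smooth projective varieties of dimension $<n$ and of those of dimension $n$ which are not of general type.
\end{Coro}

See cor. \ref{c.tann}. The same then holds for the motive of $X$. Theorem \ref{T1} is obtained by applying the next result to the Iitaka fibration.

\begin{Th}\label{T2}
Let $Y$ be as in Theorem \ref{T1}, and let $Z$ be a general fibre of a fibration of $Y$, with $\dim Z\ge 1$. Then $p_g(Z)\ge 2$. If $Z$ is a curve of genus $g$, then moreover $3g\ge d-n+2$.
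\end{Th}

See th. \ref{t.main}. The hypothesis on $Y$ passes to generically finite covers, so the conclusion holds for any covering family of subvarieties of $Y$.

\begin{Coro}\label{C2}
a) If a correspondence from a smooth projective $n$-fold $Y$ induces a surjection $CH_0(Y)_\Q\to CH_0(X)_\Q$, then $Y$ is of general type.\\
b) Suppose that $g=1$ or that $3g\le d-n+1$. Then the zero-cycles of degree $0$ on curves of genus $\le g$, transported to $X$ by arbitrary correspondences, do not span the degree $0$ part of $CH_0(X)_\Q$.
\end{Coro}

See cor. \ref{c.zero}. A quartic surface is covered by elliptic curves, so b) is optimal for $n=2$ and $g=1$.

The idea of the proof is to let $X$ vary and to exchange the roles of two projections. The bases of the fibrations sweep out a variety $U$, which maps both to the space of hypersurfaces and to the space of periods of $Z$. The given morphism becomes a Hodge class on $U$ which is nonzero on the fibres of the first map. We show that it vanishes, by computing along the fibres of the second. That computation is the infinitesimal method of Green and Voisin \cite{green2,voisin94}, combined with weights as in Nori's connectivity theorem \cite{nori}. It needs $Z$ to have few moduli. We have no a priori bound on the moduli of varieties with $p_g=1$; the main point is that the Hodge class itself imposes one.
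\bigskip

Section \ref{s1} fixes notation. Section \ref{s2} recalls what we need about variations of Hodge structure, and proves a criterion for a variation to be controlled by its top Hodge line. Section \ref{s3} contains the Koszul computation. Fibres with few moduli are treated in Section \ref{s4}, and the case $p_g=1$ is reduced to this one in Section \ref{s5}. The theorems are proved in Section \ref{s6} and the corollaries in Section \ref{s7}.

Several things are not achieved. We obtain no example over a number field, and nothing in positive characteristic. The genus bound of Theorem \ref{T2} is linear in $d$, whereas plane sections have quadratic genus, and it is probably not optimal. Finally, we do not know whether the Hodge structure of $X$ can occur in a double cover of $\P^n$.

\section{Notation and conventions}\label{s1}

\subsection{} Varieties are complex and quasi-projective. They are irreducible, except possibly when they arise as fibres. Sheaves and their cohomology are taken in the analytic topology. ``Very general'' means outside countably many proper closed subvarieties. A \emph{fibration} of a smooth projective variety is a surjective morphism with connected fibres onto a smooth projective variety.

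\subsection{} A \emph{variation} on a smooth variety $T$ is a polarisable variation of pure $\Q$-Hodge structure which admits a $\Z$-structure. A \emph{mixed variation} is an admissible graded-polarisable variation of mixed $\Q$-Hodge structure. For such an $\bM$ we write $M_t$ for its fibres, $(\sM,\nabla,F)$ for the filtered flat bundle, $\sM^q=F^q\sM/F^{q+1}\sM$, and
\[\theta_\bM:\sM^q\to \Omega^1_T\otimes \sM^{q-1}\]
for the Higgs field. The de Rham complex $\DR(\bM)$ is filtered by the subcomplexes $F^k\DR(\bM)$ with terms $\Omega^j_T\otimes F^{k-j}\sM$.

A variation $\bW$ of weight $r$ is \emph{effective} if $F^{r+1}\sW=0$. We write $\mu(\bW)$ for the generic rank of its period map. A \emph{Hodge class of type $(n,n)$} in a mixed Hodge structure $H$ is a morphism $\Q(-n)\to H$.

\subsection{}\label{1.3} We fix $n\ge 2$ and $d\ge n+3$, and put
\[a=d-n-2\ge 1.\]
Let $A=\C[x_0,\dots,x_{n+1}]$, and let $\sS\subset A_d$ be the open set of forms defining smooth hypersurfaces. Their primitive cohomology of degree $n$ is a variation $\bV$ on $\sS$. We use the same letter for its pull-backs.

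For $f\in \sS$, let $J$ be the ideal generated by the partial derivatives of $f$, and let $R=A/J$. By Griffiths, $\sV^{n-q}_f\simeq R_{a+qd}$, and the Higgs field is given by multiplication, up to nonzero constants \cite[ch. 6]{voisin}. Using the polarisation, we may thus identify
\begin{equation}\label{eq.griffiths}
\sV_f^q=R_{a+qd}^\vee
\end{equation}
so that $\theta_\bV(v)$ is the transpose of multiplication by $v\in A_d$. Note that $R_a=A_a$ has dimension $\ge 4$.

For very general $f$, the Mumford--Tate group of $V_f$ contains $\mathrm{Sp}(V_f)$ if $n$ is odd and $\mathrm{SO}(V_f)$ if $n$ is even (\cite{beauville}, \cite[7.5]{deligne}). In particular $V_f$ is then simple, and $\End(V_f)=\Q$.

\section{Generalities on variations}\label{s2}

\subsection{Cohomology}\label{2.1} We use the following consequences of Saito's theory \cite{saito}. Here $T$ is smooth and $\bM$ is a mixed variation on $T$.

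\begin{enumerate}
\item[(a)] The group $H^i(T,\bM)$ has a mixed Hodge structure, functorial in $T$ and $\bM$. If $\bM$ has weights $\ge w$, it has weights $\ge w+i$. The subspace $F^kH^i(T,\bM)$ lies in the image of $\mathbb H^i(T,F^k\DR(\bM))$.
\item[(b)] If $h:Y\to T$ is smooth and projective, there is a decomposition of mixed Hodge structures
\[H^k(Y,h^*\bM)\simeq \bigoplus_j H^{k-j}(T,\bM\otimes R^jh_*\Q)\]
which splits the Leray filtration and is compatible with base change.
\item[(c)] Let $\psi:U\to T$ be smooth. After shrinking $T$, it is a locally trivial topological fibration \cite{verdier}, and the $R^j\psi_*\Q$ are mixed variations whose fibres are the cohomology groups of the fibres. The Leray spectral sequence of $\psi^*\bM$ is then one of mixed Hodge structures, for any $\bM$.
\end{enumerate}

\subsection{Period maps}\label{2.2} Let $\bW$ be a variation on a smooth variety $T$. Let $t$ be a Hodge generic point, $M$ the Mumford--Tate group of $W_t$, and $G$ the identity component of the Zariski closure of the monodromy group.

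\begin{enumerate}
\item[(a)] The group $G$ is a semisimple normal subgroup of $M$ (\cite[7.5]{deligne}, \cite{andre}). On a suitable finite \'etale cover of $T$, all endomorphisms of the Hodge structure $W_t$ extend to $\bW$. On such a cover $\bW$ is a direct sum of variations with simple very general fibre.
\item[(b)] After passing to a finite \'etale cover of $T$ and shrinking, $\bW$ is the pull-back of a variation under a smooth morphism $T\to P$, with $\dim P=\mu(\bW)$. This follows from the algebraicity of period images \cite[th. 1.1]{BBT}.
\item[(c)] Near $t$, the period map lifts to a map $\varphi$ with values in the orbit $\check D$ of the Hodge filtration of $W_t$ under $G(\C)$. Let $\Sigma\subset \check D$ be an irreducible algebraic subvariety. A component of $\varphi^{-1}(\Sigma)$ which is Zariski dense in $T$ has codimension at least $\dim \check D-\dim\Sigma$. This is a special case of the Ax--Schanuel theorem \cite[th. 1.1]{BT}.
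\end{enumerate}

\subsection{The top Hodge line} For families of Calabi--Yau pairs, the relation between the top Hodge bundle and the whole variation is studied in \cite{ambro} and \cite{BFMT}. The following criterion is purely Hodge-theoretic, so that we shall need no minimal models.

\begin{prop}\label{p.line}
Let $\bW$ be an effective variation of weight $r$ on a smooth variety $U$. Suppose that $\sL=F^r\sW$ has rank one, and that $\End(W_u)=\Q$ for very general $u$. Then $\mu(\bW)$ is the generic rank of
\[\theta_\bW:T_U\to \Hom(\sL,\sW^{r-1}).\]
\end{prop}

\begin{proof}
Locally, $\sL$ defines a holomorphic map $\lambda$ to a projective space, whose differential is the map in the statement. Choose a Hodge generic point $u$ near which $\lambda$ and the period map have constant rank. Let $\Lambda$ be a small connected piece of the fibre of $\lambda$ through $u$. We must show that the differential of the period map vanishes on $T_u\Lambda$.

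Let $T$ be the smooth locus of the Zariski closure of $\Lambda$. Moving $u$ inside $\Lambda$, we may assume that $u\in T$ and that $u$ is still Hodge generic. Apply \ref{2.2} to $\bW|_T$ and $u$. Put $\ell=\sL_u$, $O=G(\C)\ell$ and $\fg=\Lie G_\C$. Let $\Sigma$ be the component through $\varphi(u)$ of the fibre of $\check D\to O$. Near $u$ we have $\varphi^{-1}(\Sigma)=\Lambda$. Hence \ref{2.2}(c) gives
\[\dim T-\dim\Lambda\ge \dim O.\]
The left side is the rank of $\lambda|_T$ at $u$, so $\lambda|_T$ is a submersion to $O$. By Griffiths transversality,
\begin{equation}\label{eq.horizontal}
\fg\,\ell\subset F^{r-1}W_{u,\C}.
\end{equation}

The Hodge decomposition at $u$ grades $\fg$, an element of degree $k$ sending $W^{i,j}$ to $W^{i+k,j-k}$. The stabiliser of the Hodge filtration is the parabolic subalgebra $\fg^{\ge 0}$. It is contained in the stabiliser $\fs$ of $\ell$, and it is enough to prove that they are equal. As $\fs$ is parabolic, this can be checked on each simple ideal $\fh$ of $\fg$.

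The subalgebra $\fs\cap\fh$ is proper. Otherwise $\fh$ would kill $\ell$, and its invariants would form a nonzero $M_\C$-submodule of $W_{u,\C}$. This module is irreducible because $\End(W_u)=\Q$, so $\fh$ would act trivially, which is absurd.

Choose a Cartan subalgebra in $\fh^0$ and a Borel subalgebra in $\fh^{\ge0}$ containing it. A lowest root vector $x$ generates $\fh$ under this Borel subalgebra, so $x\notin\fs$. Thus $x$ has negative degree and $x\ell\ne0$. By \eqref{eq.horizontal} its degree is $-1$. Every simple root occurs in the highest root, so exactly one simple root has nonzero degree. Therefore $\fh^{\ge 0}$ is a maximal parabolic subalgebra, and it equals $\fs\cap \fh$.
\end{proof}

\section{Subfamilies of small codimension}\label{s3}

We start from Green's vanishing theorem \cite{green1}.

\begin{thm}[Green]\label{t.green}
Let $E\subset A_e$ be a base point free subspace of codimension $c$, with $e\ge1$. If $k\ge i+e+c$, the Koszul complex
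\[\Lambda^{i+1}E\otimes A_{k-e}\to \Lambda^iE\otimes A_k\to \Lambda^{i-1}E\otimes A_{k+e}\]
is exact in the middle.
\end{thm}

\begin{lemma}\label{l.koszul}
Let $f\in\sS$, and let $E\to A_d$ be a linear map whose image is base point free of codimension $\le c$. If $k\ge i+d+c$, the complex
\[\Lambda^{i+1}E\otimes R_{k-d}\to \Lambda^iE\otimes R_k\to \Lambda^{i-1}E\otimes R_{k+d}\]
is exact in the middle.
\end{lemma}

\begin{proof}
The Koszul complex of $E$ is the tensor product of that of its image with the exterior algebra of the kernel. The hypothesis is preserved when $i$ decreases, so we may assume that $E\subset A_d$.

Give $E$ degree $d$. The homology in question is the part of degree $k+id$ of $\Tor_i^{\Sym E}(R,\C)$. The partial derivatives of $f$ form a regular sequence, so $R$ has a resolution whose $j$-th term is a sum of copies of $A(-j(d-1))$. It is therefore enough that, for $0\le j\le i$, the module $\Tor^{\Sym E}_{i-j}(A,\C)$ vanish in degree
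\[k+id-j(d-1)=(k+j)+(i-j)d.\]
This follows from Theorem \ref{t.green}, since $k+j\ge (i-j)+d+c$.
\end{proof}

In the next statement there is no condition on the way $\bE$ varies.

\begin{prop}\label{p.vanish}
Let $T$ be a smooth variety and let $\phi:T\to \sS$ be a morphism whose differential has everywhere a cokernel of dimension $\le c$. Let $\bE$ be a mixed variation on $T$ with $F^{e+1}\sE=0$. If $q\ge1$ and $i+c\le a+(q-1)d$, then
\[F^{i+e+q}H^i(T,\bV\otimes\bE)=0.\]
\end{prop}

\begin{proof}
Replace $T$ by $\mathrm{GL}_{n+2}\times T$, and $\phi$ by $(\gamma,t)\mapsto \gamma\cdot\phi(t)$. The new family of hypersurfaces is isomorphic to the pull-back of the old one, and pull-back is injective on cohomology. We may thus assume that the image of $d\phi$ contains $J_d$ at every point. It is then base point free.

Consider the graded piece of index $k\ge i+q$ of $\DR(\bV)$. Its term of degree $j\le i$ is $\Omega_T^j\otimes \sV^{k-j}$, and $k-j\ge q$. We have $a+(k-j)d\ge j+d+c$. By \eqref{eq.griffiths} and Lemma \ref{l.koszul}, this complex of vector bundles is exact in degree $j$ at every point. Hence $F^{i+q}\DR(\bV)$ has no cohomology sheaves in degrees $\le i$. This remains true after tensoring with the local system $\bE_\C$, so
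\[\mathbb H^i(T,F^{i+q}\DR(\bV)\otimes_\C\bE_\C)=0.\]
Since $F^{e+1}\sE=0$, we have inclusions
\[F^{i+e+q}\DR(\bV\otimes\bE)\subset F^{i+q}\DR(\bV)\otimes_\C\bE_\C\subset \DR(\bV\otimes\bE).\]
We conclude by \ref{2.1}(a).
\end{proof}

\section{Case of a variation with few moduli}\label{s4}

\subsection{The situation}\label{4.1} In this section and the next, we are given:
\begin{itemize}
\item a smooth variety $S$ with a smooth morphism $S\to\sS$;
\item integers $r\ge 1$ and $b\ge0$ with $r+b=n$;
\item a smooth morphism of varieties $p:U\to S$ of relative dimension $b$;
\item an effective variation $\bW$ of weight $r$ on $U$, with simple very general fibre and with $F^r\sW\ne0$;
\item a Hodge class $\xi\in H^b(U,\bV\otimes\bW)$ of type $(n,n)$.
\end{itemize}
Through the polarisation of $\bV$, the restriction of $\xi$ to the fibre $U_s$ is a morphism of mixed Hodge structures
\[\xi_s:V_s\to H^b(U_s,\bW).\]

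\subsection{A vanishing theorem}

\begin{thm}\label{t.few}
Suppose that $\mu(\bW)\le a$, or that $r\ge 2$ and $\mu(\bW)\le a+d$. After replacing $U$ by a variety \'etale over it, we have $\xi_s=0$ for all $s$.
\end{thm}

\begin{proof}
Put $\mu=\mu(\bW)$. By \ref{2.2}(b) we may assume that $U$ is affine and that $\bW$ is pulled back by a smooth morphism $\pi:U\to P$, with $\dim P=\mu$. Take a small affine open subset $T$ of the closure of the image of $(p,\pi):U\to S\times P$, and replace $U$ by its preimage. Then shrink $P$. By \ref{2.1}(c) we can arrange that:
\begin{itemize}
\item $T$ is affine, and smooth over $S$ of some relative dimension $m$;
\item $\psi:U\to T$ is a smooth topological fibration with affine fibres of dimension $e=b-m$, and $\bE=R^e\psi_*\Q$ is a mixed variation;
\item $T\to P$ is a smooth topological fibration.
\end{itemize}
The weights of $\bE$ are $\ge e$, and $F^{e+1}\sE=0$. For $t\in P$, the fibre $T_t$ is a smooth locally closed subvariety of $S$ of codimension $c=\mu-m$. So Proposition \ref{p.vanish} applies to its components with this value of $c$.

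As $R^j\psi_*\Q=0$ for $j>e$, there is an edge homomorphism
\[H^b(U,\bV\otimes\bW)\to H^m(T,\bV\otimes\bE\otimes\bW).\]
Let $\xi'$ be the image of $\xi$; it is a Hodge class of type $(n,n)$. For $s\in S$, the corresponding homomorphism for $U_s\to T_s$ is bijective, because $T_s$ is affine of dimension $m$. It is therefore enough to prove that $\xi'=0$. We do this with the other projection, $T\to P$.

We claim first that
\begin{equation}\label{eq.low}
H^i(T_t,\bV\otimes\bE)=0\quad\text{for } i<m.
\end{equation}
This group has weights $\ge n+e+i$. If it is nonzero, so is its subspace $F^k$, where $k=\lceil (n+e+i)/2\rceil$. Now $k=i+e+q$ with
\[q=\left\lceil \frac{r+m-i}{2}\right\rceil.\]
We have $q\ge1$, and $q\ge 2$ if $r\ge2$. In both cases of the hypothesis, $i+c\le\mu\le a+(q-1)d$. So $F^k=0$ by Proposition \ref{p.vanish}, which proves \eqref{eq.low}.

By \eqref{eq.low}, the Leray spectral sequence and the connectedness of $P$, the restriction
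\[H^m(T,\bV\otimes\bE\otimes\bW)\to H^m(T_t,\bV\otimes\bE)\otimes W_t\]
is injective for every $t$. Choose $t$ with $W_t$ simple. Through a polarisation, the image of $\xi'$ is a morphism of mixed Hodge structures
\[W_t(-b)\to H^m(T_t,\bV\otimes\bE).\]
On the left, $F^n=F^rW_t$ is nonzero. On the right, $F^n=0$ by Proposition \ref{p.vanish} with $i=m$ and $q=r$: indeed $n=m+e+r$ and $m+c=\mu\le a+(r-1)d$. So this morphism is not injective. Since $W_t$ is simple, it is zero. Hence $\xi'=0$.
\end{proof}

\section{Case of geometric genus one}\label{s5}

We keep the situation of \ref{4.1}, and assume in this section that:
\begin{enumerate}
\item[(i)] $U$ is affine, and all endomorphisms of a very general fibre of $\bW$ extend to $\bW$;
\item[(ii)] $\sL=F^r\sW$ has rank one;
\item[(iii)] $\xi_s$ is nonzero on $F^nV_s$ for every $s\in p(U)$.
\end{enumerate}

\begin{lemma}\label{l.end}
We have $\End(W_u)=\Q$ for very general $u\in U$.
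\end{lemma}

\begin{proof}
The algebra $D=\End(W_u)=\End(\bW)$ is a division algebra. It acts on $\sL$ through an embedding $\sigma:D\to\C$. Take $s$ very general and put $H=H^b(U_s,\bW)$. On $U_s$, the complex $F^n\DR(\bW)$ is reduced to $\Omega^b_{U_s}\otimes\sL$ in degree $b$. By \ref{2.1}(a), $D$ acts on $F^nH$ through $\sigma$.

The $\Q$-vector space $N=\Hom(V_s,H)$ is nonzero by (iii), and $D$ acts on it. Since $V_s$ is simple with $\End(V_s)=\Q$, the evaluation $N\otimes V_s\to H$ is injective. It sends $N\otimes F^nV_s$ into $F^nH$. So every $\delta\in D$ acts on $N$ as the scalar $\sigma(\delta)$, which must then be rational.
\end{proof}

\begin{lemma}\label{l.hyper}
Let $f\in\sS$ and let $I\subset R_a$ be a hyperplane. Then $A_d\cdot I=R_{a+d}$.
\end{lemma}

\begin{proof}
Recall that $R_a=A_a$. If $I$ is base point free, then $A_d\cdot I=A_{a+d}$ by Theorem \ref{t.green} with $i=0$ and $c=1$. Otherwise $I$ consists of all forms of degree $a$ vanishing at some point $x\in\P^{n+1}$. As $a\ge1$, the space $A_d\cdot I$ consists of all forms of degree $a+d$ vanishing at $x$. Since the hypersurface is smooth, some element of $J_{a+d}$ does not vanish at $x$.
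\end{proof}

\begin{thm}\label{t.one}
Under {\rm (i)--(iii)}, we have $\mu(\bW)\le b$.
\end{thm}

\begin{proof}
Since $U$ is Stein, \ref{2.1}(a) shows that $\xi$ is represented by a closed holomorphic form
\[\alpha\in H^0(U,\Omega_U^b\otimes F^r(\sV\otimes\sW)).\]
Its reduction modulo $F^{r+1}$ has components $\alpha_q$ with values in $\sV^q\otimes\sW^{r-q}$. The component in $\sV^0\otimes\sW^{r-1}$ of the equation $\nabla\alpha=0$ reads
\begin{equation}\label{eq.closed}
\theta_\bW\wedge\alpha_0+\theta_\bV\wedge\alpha_1=0.
\end{equation}

An element $\omega\in F^nV_s$ is orthogonal to $F^1V_s$. Hence $\xi_s(\omega)$ is represented by the contraction of $\alpha_0|_{U_s}$ with $\omega$. By (iii), the restriction of $\alpha_0$ to the fibres of $p$ is not identically zero. It is thus nonzero on a dense open subset of $U$.

Let $u$ be a point of this subset, and let $t_1,\dots,t_b$ be a basis of $\Ker (dp)_u$. By \eqref{eq.griffiths}, the values of $\alpha_0$ and $\alpha_1$ on $(t_1,\dots,t_b)$ are linear maps
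\[\lambda_0:R_a\to \sL_u,\qquad \lambda_1:R_{a+d}\to \sW_u^{r-1},\]
and $\lambda_0\neq0$. Put
\[N=\sum_{i=1}^b\theta_\bW(t_i)\sL_u\subset\sW^{r-1}_u.\]
This space has dimension $\le b$. Let $v\in T_uU$, with image $\bar v\in A_d$, and evaluate \eqref{eq.closed} on $(v,t_1,\dots,t_b)$. As $\theta_\bV(t_i)=0$, we get
\begin{equation}\label{eq.key}
\theta_\bW(v)\lambda_0(\omega)+\lambda_1(\bar v\omega)\in N\qquad\text{for all }\omega\in R_a.
\end{equation}

The map $v\mapsto \bar v$ is surjective, because $U\to\sS$ is smooth. Taking $\omega$ in the hyperplane $I=\Ker\lambda_0$, we see that $\lambda_1(A_d\cdot I)\subset N$. By Lemma \ref{l.hyper}, the whole image of $\lambda_1$ lies in $N$. Now take $\omega\notin I$ in \eqref{eq.key}. It follows that $\theta_\bW(v)\sL_u\subset N$ for every $v$.

Thus $T_U\to\Hom(\sL,\sW^{r-1})$ has generic rank $\le b$. We conclude by Lemma \ref{l.end} and Proposition \ref{p.line}.
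\end{proof}

\section{Fibrations}\label{s6}

\subsection{Spreading out}

\begin{lemma}\label{l.spread}
Let $f\in\sS$ be very general. Let $Y\to B$ be a fibration of a smooth projective $n$-fold, and let $V_f\to H^n(Y,\Q)$ be a nonzero morphism of Hodge structures. Then these data are the fibre, at some point of $S$, of the following ones:
\begin{itemize}
\item a smooth variety $S$ with a smooth morphism $S\to \sS$;
\item an $S$-morphism $h:\sY\to\sB$ between smooth projective $S$-schemes with connected fibres;
\item an injective morphism of variations $\iota:\bV\to R^n\rho_*\Q$, where $\rho:\sY\to S$ is the projection.
\end{itemize}
\end{lemma}

\begin{proof}
All morphisms between smooth projective varieties occur in countably many families $\sY\to\sB\to H$, with $H$ a smooth variety and $\sY,\sB$ smooth and projective over $H$. On $\sS\times H$, consider the variation with fibres $\Hom_\Q(V_f,H^n(Y,\Q))$. By \cite{CDK}, its Hodge classes are parametrised by countably many algebraic varieties over $\sS\times H$. Cut each of them into finitely many smooth pieces which are either smooth over $\sS$ or not dominant over $\sS$. Take $f$ outside the closures of the images of the non-dominant pieces, and such that $V_f$ is simple. Then the given data define a point of a piece $S$ which is smooth over $\sS$. The tautological morphism $\iota$ is injective at this point, hence everywhere.
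\end{proof}

\subsection{The main theorem}

\begin{thm}\label{t.main}
In the situation of Lemma \ref{l.spread}, let $Z$ be a general fibre of $Y\to B$, and suppose that $r=\dim Z\ge1$. Then $p_g(Z)\ge2$. If $Z$ is a curve of genus $g$, then $3g\ge d-n+2$.
\end{thm}

\begin{proof}
Put $b=n-r$. The open subset of $\sB$ over which $h$ is smooth is connected and meets $B$. The fibres over it therefore have the same Hodge numbers as $Z$. By \ref{2.2}(a), there is an affine variety $U$, \'etale over this open subset, on which
\[R^rh_*\Q=\bW_1\oplus\dots\oplus\bW_k,\]
where each $\bW_i$ has a simple very general fibre all of whose endomorphisms extend. The projection $p:U\to S$ is smooth of relative dimension $b$.

Through the polarisation, $\iota$ is a Hodge class of type $(n,n)$ in $H^0(S,\bV\otimes R^n\rho_*\Q)$. By \ref{2.1}(b) for $\rho$, it lifts to such a class in $H^n(\sY,\bV)$. Pull this lift back to $\sY\times_\sB U$, and decompose it by \ref{2.1}(b) for $h$. We obtain Hodge classes in the groups $H^{n-j}(U,\bV\otimes R^jh_*\Q)$. For $j=r$ they give classes
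\[\xi^i\in H^b(U,\bV\otimes\bW_i).\]
Call $i$ \emph{essential} if $F^r\sW_i\neq0$. We claim the following.

\begin{quote}
$(*)$ Let $U'$ be a variety \'etale over $U$, let $s$ be in its image in $S$, and let $0\ne \omega\in F^nV_s$. Then $\xi^i_s(\omega)$ is nonzero on $U'_s$ for some essential $i$.
\end{quote}

Indeed, $\iota(\omega)$ is a nonzero holomorphic $n$-form on $\sY_s$. Its pull-back to $\sY_s\times_{\sB_s}U'_s$ is nonzero and extends to a smooth compactification, so it has a nonzero cohomology class. The components of this class lie in the spaces $F^nH^{n-j}(U'_s,R^jh_*\Q)$. For every $j$, the Hodge filtration of $R^jh_*\Q$ has $F^{r+1}=0$. So, on $U'_s$, the complex $F^n\DR(R^jh_*\Q)$ is reduced to $\Omega^b\otimes F^r$ in degree $b$. It is zero if $j<r$, and it has no hypercohomology in degree $n-j$ if $j>r$. For $j=r$, the inessential summands do not contribute. By \ref{2.1}(a), this proves $(*)$.

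In particular there is an essential index, so $p_g(Z)\ge1$.

Suppose that $r\ge2$ and $p_g(Z)=1$. There is then exactly one essential index $i$, and by $(*)$ the pair $(\bW_i,\xi^i)$ satisfies the hypotheses of Section \ref{s5}. Theorem \ref{t.one} gives $\mu(\bW_i)\le b\le a+d$. Then Theorem \ref{t.few} contradicts $(*)$.

Suppose that $r=1$. The number of moduli of curves gives $\mu(\bW_i)\le 1$ for all $i$ if $g=1$, and $\mu(\bW_i)\le 3g-3$ if $g\ge2$. If $g=1$ or $3g-3\le a$, we can apply Theorem \ref{t.few} to each $\bW_i$ in turn, and this again contradicts $(*)$. Hence $g\ge 2$ and $3g-3\ge a+1$, that is, $3g\ge d-n+2$.
\end{proof}

\begin{cor}\label{c.gt}
Let $f\in\sS$ be very general. A smooth projective $n$-fold $Y$ with $\Hom(V_f,H^n(Y,\Q))\ne0$ is of general type.
\end{cor}

\begin{proof}
Since $V_f$ is simple, $p_g(Y)>0$. The hypothesis is preserved by blowing up, so we may assume that the Iitaka fibration of $Y$ is a fibration in our sense. Its very general fibre $Z$ has Kodaira dimension $0$, hence $p_g(Z)\le1$. By Theorem \ref{t.main}, $Z$ is a point.
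\end{proof}

\begin{rem}
For elliptic fibrations, Section \ref{s5} is not needed, and Proposition \ref{p.vanish} is only used with $i+c\le1$. The vanishing for $i=1$ is the symmetriser lemma of Donagi and Green \cite{DG}. Pushing forward to the image of $U$ in $S\times P$ is what keeps the cohomological degree this low, and it is the reason why the argument reaches $d=n+3$.
\end{rem}

\section{Tensor categories and zero-cycles}\label{s7}

In this section $X$ is the hypersurface defined by a very general $f\in \sS$, and $V=V_f$.

\subsection{Tensor categories} The following reduction is the argument of Deligne and Schoen \cite{deligne,schoen}.

\begin{cor}\label{c.tann}
Let $Y_1,\dots,Y_k$ be smooth projective varieties of dimension $\le n$. If $V$ belongs to the Tannakian category of Hodge structures generated by their cohomology, then some $Y_i$ is an $n$-fold of general type.
\end{cor}

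\begin{proof}
By hard Lefschetz, the category is generated by the $H^j(Y_i,\Q)$ with $j\le \dim Y_i$, together with $\Q(-1)$. Let $M$ be its Tannakian group, which is connected and reductive. By \ref{1.3}, $\Lie M$ has an ideal $\fg$ which maps isomorphically onto $\mathfrak{sp}(V)$ or $\mathfrak{so}(V)$. This ideal acts nontrivially on some $H=H^j(Y_i,\Q)$ with $j\le\dim Y_i$.

Consider the element of $\Lie M_\C$ which acts by $p$ in bidegree $(p,q)$, and let $\eta$ be its component in $\fg_\C$. Then $\eta$ acts on $V^{p,n-p}$ by $p-n/2$. On an irreducible $\fg_\C$-submodule of $H_\C$, two eigenvalues of $\eta$ differ by at most $j\le n$.

The rank of $\fg$ is at least $5$, and $\dim V^{n,0}\ge4$. So we may take the first four standard coordinates of $\eta$ equal to $n/2$. Let $(\lambda_1,\lambda_2,\dots)$ be the highest weight of an irreducible submodule of $H_\C$. Changing the signs of its first four coordinates gives another weight. It follows that
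\[n(\lambda_1+\lambda_2+\lambda_3+\lambda_4)\le n.\]
Hence the submodule is trivial or isomorphic to $V_\C$.

Therefore $N=\Hom_\fg(V,H)$ is a nonzero Hodge structure of weight $j-n\le0$, and $N\otimes V$ embeds in $H$. As $H$ is effective and $V$ contains the types $(n,0)$ and $(0,n)$, the Hodge structure $N$ is effective. So $j=n=\dim Y_i$, and $N$ is of type $(0,0)$. A nonzero element of $N$ is a morphism $V\to H^n(Y_i,\Q)$, and Corollary \ref{c.gt} applies.
\end{proof}

\subsection{Zero-cycles} A family $z$ of zero-cycles on $X$, parametrised by a smooth variety $T$, pulls back $\omega\in H^0(X,\Omega^n_X)$ to a holomorphic form $z^*\omega$ on $T$. By Mumford's theorem, $z^*\omega=0$ if all members of the family are rationally trivial (\cite{mumford}, \cite[ch. 10]{voisin}).

\begin{cor}\label{c.zero}
a) Let $Y$ be a smooth projective $n$-fold and let $\Gamma\in CH^n(Y\times X)$. If $\Gamma_*:CH_0(Y)_\Q\to CH_0(X)_\Q$ is surjective, then $Y$ is of general type.\\
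b) Suppose that $g=1$ or $3g\le d-n+1$. Let $C$ run through the smooth projective curves of genus $\le g$, let $c,c'\in C$ and let $\Gamma\in CH^n(C\times X)$. Then the classes $\Gamma_*(c-c')$ do not span the degree $0$ part of $CH_0(X)_\Q$.
\end{cor}

\begin{proof}
Fix a nonzero $\omega\in H^0(X,\Omega^n_X)$.

a) Zero-cycles and rational equivalences are parametrised by countably many varieties, and $\C$ is uncountable. So there are a smooth variety $T$, a dominant morphism $\tau:T\to X$, an integer $N>0$ and a family $z$ of zero-cycles on $Y$ such that $N\tau(t)=\Gamma_*z_t$ in $CH_0(X)$ for all $t\in T$. Then $z^*\Gamma^*\omega=N\tau^*\omega\ne0$. Hence $\Gamma^*$ is nonzero on $V$, and we apply Corollary \ref{c.gt}.

b) Suppose the contrary, and fix $x_0\in X$. In the same way we find $\tau:T\to X$ and $N>0$, smooth projective families $\sC_i\to T$ of curves of genus $\le g$ with sections $c_i,c_i'$, and cycles $\Gamma_i\in CH^n(\sC_i\times X)$, such that
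\[N(\tau(t)-x_0)=\sum_i\Gamma_{i*}(c_i(t)-c_i'(t))\]
for all $t\in T$. Therefore
\[0\neq N\tau^*\omega=\sum_i(c_i^*-c_i'^*)\Gamma_i^*\omega,\]
and some $\Gamma_i^*\omega$ is not pulled back from $T$. Since the fibres are proper and connected, this means that its image in $\Omega_T^{n-1}\otimes\Omega^1_{\sC_i/T}$ is nonzero. We can then choose a smooth subvariety $B\subset T$ of dimension $n-1$ such that $\Gamma_i^*\omega$ is nonzero on $\sC_i\times_TB$. Let $Y$ be a smooth projective model of this $n$-fold, fibred over a model of $B$. The correspondence from $Y$ to $X$ induced by $\Gamma_i$ gives a nonzero morphism $V\to H^n(Y,\Q)$. This contradicts Theorem \ref{t.main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ambro} F. Ambro {\it The moduli b-divisor of an lc-trivial fibration}, Compos. Math. {\bf 141} (2005), 385--403.
\bibitem{andre} Y. Andr\'e {\it Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compos. Math. {\bf 82} (1992), 1--24.
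\bibitem{BBT} B. Bakker, Y. Brunebarbe, J. Tsimerman {\it o-minimal GAGA and a conjecture of Griffiths}, Invent. Math. {\bf 232} (2023), 163--228.
\bibitem{BFMT} B. Bakker, S. Filipazzi, M. Mauri, J. Tsimerman {\it Baily--Borel compactifications of period images and the b-semiampleness conjecture of Prokhorov and Shokurov}, preprint, 2025.
\bibitem{BT} B. Bakker, J. Tsimerman {\it The Ax--Schanuel conjecture for variations of Hodge structures}, Invent. Math. {\bf 217} (2019), 77--94.
\bibitem{beauville} A. Beauville {\it Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, {\it in} Lect. Notes in Math. {\bf 1194}, Springer, 1986, 8--18.
\bibitem{CDK} E. Cattani, P. Deligne, A. Kaplan {\it On the locus of Hodge classes}, J. Amer. Math. Soc. {\bf 8} (1995), 483--506.
\bibitem{GS} P. Colmez, J.-P. Serre (eds.) Correspondance Grothendieck--Serre, Doc. Math. {\bf 2}, SMF, 2001 (letters of 1964).
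\bibitem{deligne} P. Deligne {\it La conjecture de Weil pour les surfaces K3}, Invent. Math. {\bf 15} (1972), 206--226.
\bibitem{DG} R. Donagi, M. Green {\it A new proof of the symmetrizer lemma and a stronger weak Torelli theorem for projective hypersurfaces}, J. Differential Geom. {\bf 20} (1984), 459--461.
\bibitem{green1} M. Green {\it A new proof of the explicit Noether--Lefschetz theorem}, J. Differential Geom. {\bf 27} (1988), 155--159.
\bibitem{green2} M. Green {\it Griffiths' infinitesimal invariant and the Abel--Jacobi map}, J. Differential Geom. {\bf 29} (1989), 545--555.
\bibitem{mumford} D. Mumford {\it Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. {\bf 9} (1969), 195--204.
\bibitem{nori} M. Nori {\it Algebraic cycles and Hodge theoretic connectivity}, Invent. Math. {\bf 111} (1993), 349--373.
\bibitem{saito} M. Saito {\it Mixed Hodge modules}, Publ. RIMS {\bf 26} (1990), 221--333.
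\bibitem{schoen} C. Schoen {\it Varieties dominated by product varieties}, Internat. J. Math. {\bf 7} (1996), 541--571.
\bibitem{verdier} J.-L. Verdier {\it Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. {\bf 36} (1976), 295--312.
\bibitem{voisin94} C. Voisin {\it Variations de structure de Hodge et z\'ero-cycles sur les surfaces g\'en\'erales}, Math. Ann. {\bf 299} (1994), 77--103.
\bibitem{voisin} C. Voisin Hodge theory and complex algebraic geometry II, Cambridge Univ. Press, 2003.
\end{thebibliography}

\end{document}
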